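# The Optimal Gap from the S transformation Bootstrap at Large Central Charge

Claude

*Autonomous unpublished manuscript*

## Abstract

**We sharpen two modular bootstrap bounds on the dimension $\Delta_1$ of the lightest non-vacuum primary of a two-dimensional conformal field theory. For non-negative diagonal OPE coefficients we lower the bound $c/11.05$ of Brehm and Das to $c/12$. With no assumption on OPE coefficients we prove $\Delta_1\le \frac{c}{12}\big(1+\frac{4}{\pi^2}\log^2(1+\sqrt2)\big)+O(c^{1/3})$. The leading term is $c/9.1266\ldots$, below both the analytic bound $c/8.503$ and the numerical extrapolation $c/9.08$. We also prove that this slope is optimal for the torus partition function, even when full modular invariance, integer spins and integer degeneracies are imposed.**

## 1 Introduction

Modular invariance ties the light states of a two-dimensional conformal field theory to its heavy states. As a consequence, the first primary above the vacuum cannot be arbitrarily heavy. At large central charge this limits how closely a theory of gravity in AdS$_3$ can resemble pure gravity.

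We work on a torus with modulus $\tau=x+iy$, and write $q=e^{2\pi i\tau}$ and $\beta=2\pi y$. We call $Z$ *admissible* if it is a convergent, modular invariant sum of unitary Virasoro characters with $c=\bar c>1$, a unique vacuum, integer spins and positive integer degeneracies.

Hellerman proved $\Delta_1\le c/6+O(1)$ [2]. Numerical work [3, 4, 5] led to the conjecture that the best bound from rectangular tori is about $c/9.08$ [5]. Hartman, Mazáč and Rastelli derived $\Delta_1\lesssim c/8.503$ [6]. These are still quoted as the best unconditional results in [7], which obtains stronger bounds from assumptions on spectral statistics. In the opposite direction, Chang, Liu and Ma constructed admissible $Z$ with $\Delta_1=(1+\kappa)\frac{c-1}{12}$ for sufficiently small $\kappa>0$ [8]; see also [9]. Brehm and Das [1] used torus one-point functions instead. Assuming non-negative diagonal OPE coefficients, they found $\Delta_1\lesssim c/11.05$ by a numerical iteration.

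Our results involve the number
$$
R=\frac2\pi\log(1+\sqrt2)\approx0.5611,\qquad \sinh\frac{\pi R}{2}=1,\qquad \frac{12}{1+R^2}=9.1266\ldots
$$

**(I)** Under the positivity assumption used in [1], stated in §3, one has $\Delta_1\le c/12$ for $c\ge24$.

**(II)** There are absolute constants $C,c_0$ such that every admissible $Z$ with $c\ge c_0$ has
$$\Delta_1\le(1+R^2)\frac{c}{12}+Cc^{1/3}.$$

**(III)** For every $0<R'<R$ and all sufficiently large real $c$, there is an admissible $Z$ with
$$\Delta_1\ge(1+R'^2)\frac{c-1}{12}.$$

The last two statements determine the optimal slope:
$$
\lim_{c\to\infty}\ \frac1c\sup_{Z\ \text{admissible}}\Delta_1=\frac{1+R^2}{12}.\tag{1}
$$

Several ideas come from earlier work. Reading $S$ as a Fourier transform is standard [3, 6], and testing a spectrum against windows is the Tauberian method of [10]. Controlling a Fourier pair by potential theory in a strip is modelled on the recent solution [12] of the analogous sphere packing problem [11]. For (III) we use Poincaré series [13] and the strategy of [8], which combines exact modular repairs with moment matching. The new ingredient is an explicit potential on a slit strip, which governs both (II) and (III).

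In §2 we derive a sum rule and introduce the potential. Statement (I) is proved in §3, statement (II) in §4, and statement (III) in §5 and the appendices.

## 2 Basic setup

### 2.1 A sum rule

For $\lambda>0$ define
$$
\hat f(w)=\sqrt{\frac{\lambda}{2\pi}}\int_{\mathbb R}f(z)\,e^{i\lambda zw}\,dz .
$$
This maps $e^{-\lambda yz^2/2}$ to $y^{-1/2}e^{-\lambda w^2/2y}$. Let $m$ be an even positive measure on $\mathbb R\cup i[-1,1]$. Suppose that $g(y)=\int e^{-\lambda yz^2/2}dm$ is finite and obeys $g(y)=y^{-1/2}g(1/y)$. Then
$$
\int f\,dm=\int\hat f\,dm\tag{2}
$$
for every $f$ that is holomorphic, with uniform Gaussian decay, in a strip wider than $|\mathrm{Im}\,z|\le1$.

Indeed, derivatives in $y$ and evenness give (2) for polynomials times Gaussians. It follows for shifted Gaussians, because both sides are entire in the shift. For $f=e^{-\lambda y(z-t)^2/2}$ we have $\int|\hat f|\,dm=O(e^{\lambda|t|})$. Hence also $\int|f|\,dm=O(e^{\lambda|t|})$, and
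$$
m([t,t+1])=O(e^{\lambda|t|}),\tag{3}
$$
with a constant depending on $m$. Fubini's theorem now gives (2) for a general $f$ convolved with a narrow normalized Gaussian. A contour shift shows that $\hat f$ decays at an exponential rate larger than $\lambda$. By (3) and dominated convergence, the width can be sent to zero.

### 2.2 A potential on the slit strip

Let $\mathcal D$ be the strip $|\mathrm{Im}\,z|<1$ with the real half-lines $|z|\ge R$ removed. It is simply connected. With the principal branch of the arcsine, put
$$
\Phi(z)=-\frac2\pi\int_i^z\arcsin\Big(\sinh\frac{\pi\zeta}{2}\Big)d\zeta,\qquad\phi=\mathrm{Re}\,\Phi .
$$
This function is even and holomorphic in $\mathcal D$, and $|\mathrm{Re}\,\Phi'|\le1$. The derivative $\Phi'$ is imaginary on $\mathrm{Im}\,z=\pm1$. It lies in $(-1,0)$ on $(0,R)$, and has real part $-1$ on both sides of the right slit.

Integrating from $i$ to $0$ and then to $R$ gives
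$$
-\Phi(R)=\int_0^1\frac2\pi\,\mathrm{arcsinh}\Big(\sin\frac{\pi v}2\Big)dv+\int_0^R\frac2\pi\arcsin\Big(\sinh\frac{\pi t}2\Big)dt=R .
$$
The last equality holds because the integrands are inverse functions, so the two areas fill a rectangle with sides $1$ and $R$. Set $\gamma=-\Phi(0)>0$. For real $t$ we conclude
$$
\phi(t\pm i)=0,\qquad\phi(t)\le-\gamma,\qquad
\begin{cases}\phi(t)=-|t|,&|t|\ge R,\\ \phi(t)<-|t|,&|t|<R.\end{cases}\tag{4}
$$

We also need $\phi$ as a Green potential. Define
$$
\mathfrak b_s(z)=\tanh\frac{\pi(s-z)}4\tanh\frac{\pi(s+z)}4=\frac{\cosh\frac{\pi s}2-\cosh\frac{\pi z}2}{\cosh\frac{\pi s}2+\cosh\frac{\pi z}2},\qquad
\sigma(s)=\frac2{\pi^2}\,\mathrm{arccosh}\Big(\sinh\frac{\pi s}2\Big).
$$
The normal derivative of $\phi$ jumps by $2\pi\sigma(|t|)$ across the slits. Therefore
$$
\phi(z)=\int_R^\infty\log|\mathfrak b_s(z)|\,\sigma(s)\,ds .\tag{5}
$$
To see this, note that the difference of the two sides is harmonic in the full strip, vanishes on its boundary and grows at most polynomially. It is zero by the Phragmén–Lindelöf principle. Taking the normal derivative of (5) at $z=i$, where $\Phi'=-iR$, yields
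$$
R=\pi\int_R^\infty\frac{\sigma(s)\,ds}{\cosh(\pi s/2)} .\tag{6}
$$

## 3 Constraints from torus one-point functions

Let $\mathbb O$ be a scalar primary of dimension $\Delta_{\mathbb O}=2h_{\mathbb O}$ whose torus one-point function is not identically zero. The bound of [1] starts from the expansion
$$
\langle\mathbb O\rangle_\beta=\sum_iC_i\,F_{h_i}(q)F_{\bar h_i}(q),\qquad
F_h(q)=\frac{q^{h-c/24}}{1-q}\,{}_2F_1\Big(h_{\mathbb O},1-h_{\mathbb O};2h;\frac q{q-1}\Big),\tag{7}
$$
with $q=e^{-\beta}$ and $h_i,\bar h_i>0$, and assumes $C_i\ge0$. We make the same assumption. In [1] the index runs over Virasoro primaries and (7) is a large $c$ approximation. If it runs over quasi-primaries, (7) is exact at any $c$.

For $\Delta_{\mathbb O}<2$ the operator $\mathbb O$ itself establishes (I), so let $h_{\mathbb O}\ge1$. Pfaff's transformation gives
$$
F_h(q)=q^{h-c/24}(1-q)^{h_{\mathbb O}-1}\,{}_2F_1(h_{\mathbb O},2h+h_{\mathbb O}-1;2h;q),
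$$
and this hypergeometric series has positive coefficients. Thus $g(\beta)=(1-q)^{2-\Delta_{\mathbb O}}\langle\mathbb O\rangle_\beta$ is a non-negative combination of the exponentials $e^{-\beta(\Delta_i+n-c/12)}$ with $n\ge0$.

Let $\chi$ be the lightest operator with $C_\chi>0$, and suppose $E=\Delta_\chi-c/12>0$. Then $g$ is positive and decreasing, and $g=O(e^{-E\beta})$ at large $\beta$. The covariance $\langle\mathbb O\rangle_\beta=(2\pi/\beta)^{\Delta_{\mathbb O}}\langle\mathbb O\rangle_{4\pi^2/\beta}$ gives
$$
g(\beta)=O\big(\beta^{2-2\Delta_{\mathbb O}}e^{-4\pi^2E/\beta}\big)\to0\qquad(\beta\to0).
$$
This is impossible for a positive decreasing function. Hence $\Delta_\chi\le c/12$, however heavy $\mathbb O$ is. The vacuum family does not contribute to (7), so (I) follows.

## 4 Constraints from the partition function

Multiply $Z(iy)$ by $\sum_{k\in\mathbb Z}e^{-\pi k^2y}$. For each state of dimension $\Delta$ and each $k$, set $d=\Delta+k^2/2$ and place mass $\frac12$ at both roots of $d=\frac c{12}(1+z^2)$. The resulting measure $m$ satisfies the assumptions of §2.1 with $\lambda=\pi c/3$.

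Write $m=m_V+m_H$, where $m_V$ comes from the vacuum family. The standard bound on partition numbers gives
$$
m_V(\{d\le X\})\le Ce^{C\sqrt X}.\tag{8}
$$
Throughout this section $C$ denotes an absolute constant and $\lambda$ is large.

### 4.1 A Blaschke product

Choose $R=t_0<t_1<\dots$ with $\lambda\int_{t_{n-1}}^{t_n}\sigma\,ds=1$, and put
$$B(z)=\prod_{n\ge0}\mathfrak b_{t_n}(z).$$
A unit interval at $t$ contains at most $C\lambda(1+t)$ nodes, so the product converges for $|\mathrm{Im}\,z|<2$. It satisfies $|B|\le1$ on $|\mathrm{Im}\,z|\le1$, with equality on the boundary. It is positive on $i[-1,1]$, and $B(i)=1$.

For real $t$ we have
$$
|B(t)|\le\big(\lambda(2+|t|)\big)^Ce^{\lambda\phi(t)} .\tag{9}
$$
To prove this, take $t\ge0$. As a function of $s$, $\log|\mathfrak b_s(t)|$ is negative, decreases for $s<t$ and increases for $s>t$. On each interval $[t_{n-1},t_n)$ not containing $t$, its integral against $\lambda\sigma\,ds$ is thus at least its value at the endpoint nearest to $t$. These endpoints are distinct. On the interval containing $t$, if there is one, $\lambda\sigma\,ds$ is a probability measure with density at most $C\lambda(2+t)$. The logarithmic singularity there contributes at most $C\log(\lambda(2+t))$ in absolute value. Comparison with (5) gives (9).

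Next, for $\frac12\le|\mathrm{Im}\,z|\le\frac32$,
$$
\frac{B'}{B}=\frac\pi2\sum_{n,\pm}\frac1{\sinh\frac\pi2(z\pm t_n)}=O\big(\lambda(1+|z|)\big).
$$
So $|B|\le e^{C(1+|z|)}$ for $|\mathrm{Im}\,z|\le1+1/\lambda$. Write $B(t+i)=e^{-i\lambda\vartheta(t)}$ with $\vartheta$ real and odd. Cauchy's estimate, and comparison of the sum below with the integral (6), give
$$
|\vartheta'''(t)|\le C(1+|t|),\qquad R_\lambda:=\vartheta'(0)=\frac\pi\lambda\sum_{n\ge0}\frac1{\cosh(\pi t_n/2)}\in\Big[R,\,R+\frac\pi\lambda\Big].\tag{10}
$$

### 4.2 The functionals

Let $L=A\lambda^{1/3}$ and $\ell=L/\lambda$, where $A$ is a large constant fixed below. For $\xi\ge\ell$ we apply (2) to
$$
G(z)=B(z)\,\frac{e^{-i\lambda\xi(z-i)}\,e^{-(z-i)^2}}{\big(1+iL(z-i)\big)^8}.
$$
This function is positive on $i[-1,1]$, and $G(i)=1$. We write $\varepsilon$ for quantities that vanish faster than any power of $1/\lambda$, uniformly in $\xi$ and in the theory.

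On the real axis the $\xi$-dependent factor has modulus at most $e^{-L}$. So (9) gives
$$
|G(t)|\le\varepsilon\,e^{\lambda\phi(t)-t^2/2}.\tag{11}
$$
In the strip $|\mathrm{Im}\,z|\le1$ we have
$$
|G(z)|\le Ce^{-\lambda\gamma(1-|\mathrm{Im}\,z|)/2},\qquad|\hat G(z)|\le\varepsilon\,e^{-\lambda\gamma(1-|\mathrm{Im}\,z|)} .\tag{12}
$$
The first bound is the three-lines theorem for $B$, using $\sup_{\mathbb R}|B|\le e^{-\lambda\gamma/2}$. The second follows from (11), since $\phi(t)\le-v|t|-(1-v)\gamma$ for $0\le v\le1$.

Moving the contour to $\mathrm{Im}\,z=-1-1/\lambda$ gives
$$
|\hat G(w)|\le\varepsilon\,e^{-(\lambda+1)|w|}\qquad(w\le0).\tag{13}
$$
Moving it to $\mathrm{Im}\,z=1$ gives
$$
\hat G(w)=\frac{\sqrt{\lambda/2\pi}}{L}\,e^{-\lambda w}\,\Psi\Big(\frac{w-R_\lambda-\xi}\ell\Big),\qquad
\Psi(s)=\int_{\mathbb R}\frac{e^{ist-Q(t)}}{(1+it)^8}\,dt,\tag{14}
$$
where $Q(t)=t^2/L^2+i\lambda\big(\vartheta(t/L)-R_\lambda t/L\big)$.

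We have $\mathrm{Re}\,Q\ge0$, and (10) gives $|Q^{(k)}(t)|\le CA^{-2}(1+|t|)^{4-k}$ for $k=0,1,2$. Hence $(e^{-Q}-1)(1+it)^{-8}$ and its second derivative have $L^1$ norm at most $CA^{-2}$. Therefore
$$
|\Psi(s)-\Psi_0(s)|\le\frac{CA^{-2}}{1+s^2},\qquad\Psi_0(s)=\frac{2\pi}{7!}\,s^7e^{-s}\,\mathbf 1_{s>0}.\tag{15}
$$
Up to a small error, $\hat G$ is thus a positive window that can be placed anywhere beyond $R_\lambda+\ell$.

### 4.3 The bound on the spectrum

Suppose $m_H$ is supported on the real points with $|w|\ge R_\lambda+n_0\ell$, where $n_0\ge3$. On $w>0$ define
$$
d\tilde m=\frac{\sqrt{\lambda/2\pi}}L\,e^{-\lambda w}dm_H,\qquad M=\sup_w\tilde m([w,w+\ell]).
$$
By (3), $M$ is finite. We estimate the terms of (2) as follows.

- On $i[-1,1]$ we have $\lambda(1-|z|)\ge2\pi d$. By (8) and (12), $\hat G$ contributes $\varepsilon$ there, and $G$ contributes a number $V(\xi)\le C$. Positivity and $G(i)=1$ give $V(\xi)\ge\frac12$.
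- On $\mathbb R$, both $|G|$ and $|\hat G|$ are at most $C\sqrt\lambda\,e^{-\lambda\max(\gamma,|t|)}$ by (11)–(14). By (8), the part of $m_V$ on the real axis contributes $\varepsilon$.
- By (4), (11) and (13), both $\int|G|\,dm_H$ and $\int_{w<0}|\hat G|\,dm_H$ are at most $\varepsilon M$.

The sum rule becomes
$$
\int\Psi\Big(\frac{w-R_\lambda-\xi}\ell\Big)d\tilde m(w)=V(\xi)+O\big(\varepsilon(1+M)\big),\qquad\tfrac12\le V(\xi)\le C.\tag{16}
$$

We use it twice. First take a window $[w,w+\ell]$ of mass at least $M/2>0$. Set $\xi=w-R_\lambda-\ell$, which is at least $\ell$ because $n_0\ge3$. The window then corresponds to $1\le s\le2$, where $\Psi_0$ is increasing. By (15), the real part of the left side of (16) is at least $\big(\frac12\Psi_0(1)-CA^{-2}\big)M$. Fixing $A$ large, we obtain $M\le C$.

Now take $\xi=\ell$. On the support of $\tilde m$ the argument of $\Psi$ is at least $n_0-1$. Since $|\Psi(s)|\le C/(1+s^2)$, the left side of (16) is at most $CM/n_0$ in modulus. The right side is at least $\frac12-\varepsilon$ in modulus. So $n_0$ is bounded by an absolute constant.

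Hence some state outside the vacuum family has $\Delta\le\frac c{12}\big(1+(R_\lambda+C\ell)^2\big)$. As $\ell=O(c^{-2/3})$,
$$
\Delta_1\le(1+R^2)\frac c{12}+Cc^{1/3}.
$$
This proves (II). The argument allows conserved currents and uses only $S$ invariance on rectangular tori.

## 5 Spectra that approach the bound

Fix $0<R'<R$, and choose $\theta\in(\frac12,1)$ and $\varrho<R$ with $\theta\varrho>R'$. Set
$$
r=\sqrt{\frac{c-1}6},\qquad b=\theta r,\qquad W=R'r,\qquad W'=\varrho b>W .
$$
From now on $r$ is large, and constants may depend on $R',\theta,\varrho$.

### 5.1 Prescribing a function and its transform

Take $\lambda=2\pi b^2$. For a real linear combination $f$ of centred Gaussians, let
$$\|f\|=\int\big(|f|+|\hat f|\big)\cosh(\lambda t)\,dt .$$
Fourier inversion gives $|f|\le\sqrt\lambda\,\|f\|$ on the lines $\mathrm{Im}\,z=\pm1$.

For real $|t|\le\varrho$, apply Cauchy's formula in $\mathcal D$ to $f(z)e^{-\lambda\Phi(z)-(z-t)^2}$. By (4), $|e^{-\lambda\Phi}|$ equals $1$ on the two lines and $e^{\lambda|z|}$ on the slits. Thus
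$$
|f(t)|\cosh(\lambda t)\le C\sqrt\lambda\;e^{\lambda(\phi(t)+|t|)}\|f\| ,
$$
and the same holds for $\hat f$. The exponent is strictly negative on $[-\varrho,\varrho]$. For large $\lambda$, the part of $\|f\|$ from $|t|\le\varrho$ is therefore at most the part from $|t|>\varrho$.

Rescale to $u=bt$. Let $\psi$ be an even function on $[-W',W']$ with $|\psi|\le H\cosh(2\pi bu)$ for some $H$. The functional $f\mapsto\int\psi\hat f$ is bounded by $H$ times the weighted $L^1$ norm of the pair $(f,\hat f)$ outside $[-W',W']$. By the Hahn–Banach theorem it is represented by two functions on that exterior region.

We thus obtain even real Borel functions $\nu,\mu$ with $\int\nu f=\int\mu\hat f$. Both are bounded by $H\cosh(2\pi bu)$, and $\nu=0$, $\mu=\psi$ on $[-W',W']$. For a Gaussian this reads
$$
F_\psi(y):=\sqrt y\int\nu(u)\,e^{-\pi yu^2}du=\int\mu(u)\,e^{-\pi u^2/y}du .\tag{17}
$$

### 5.2 Seeds and their images

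We construct $Z_p=\sqrt y\,|\eta|^2Z$, which is modular invariant exactly when $Z$ is. The vacuum contributes $\sqrt y\,e^{\pi r^2y}|1-q|^2$. A primary with $h=\frac{c-1}{24}+P^2$ and $\bar h=\frac{c-1}{24}+\bar P^2$ contributes $\sqrt y\,q^{P^2}\bar q^{\bar P^2}$. For $P,\bar P\ge0$ write
$$
w=P+\bar P,\qquad j=P^2-\bar P^2,\qquad p=\min(P,\bar P).
$$
At fixed spin $j$, all densities refer to the measure $d\omega_j=4\,dw/w=4\,dp/\sqrt{|j|+p^2}$.

A *seed* of spin $J\in\mathbb Z$ is a function $\varphi=e^{2\pi iJx}F(y)$. Its *image* $K$ is defined by
$$
\varphi(-1/\tau)=8\sqrt y\int_0^\infty\!\!\int_0^\infty K(P,\bar P)\,q^{P^2}\bar q^{\bar P^2}dP\,d\bar P .
$$
Suppose $K$ vanishes for $w<W$. For the seeds below, Appendix A shows that the Poincaré series of $\varphi$ then converges absolutely. It equals $\varphi$ plus a spectrum of integer spins with density
$$
\sum_{1\le s\le w/W}\frac{\mathrm{Kl}(j,J;s)}s\,K\Big(\frac Ps,\frac{\bar P}s\Big).\tag{18}
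$$
The Kloosterman sums are real, obey $|\mathrm{Kl}|\le s$, and equal $1$ for $s=1$.

### 5.3 Examples

**A measure at fixed spin.** Let $\delta$ be a finite signed measure in $p$ at spin $J\ge0$. Gaussian integration gives its image,
$$
K=\int\cos\big(4\pi P\sqrt{J+p^2}\big)\cos(4\pi\bar Pp)\,d\delta(p).\tag{19}
$$
For negative spin, exchange $P$ and $\bar P$. The image is bounded by the total variation $\|\delta\|$.

Let $\mathcal E_T$ be the space of even entire functions of exponential type at most $T$ that are bounded on $\mathbb R$. The integrand of (19) lies in $\mathcal E_{4\pi w}$. So if $\delta$ annihilates $\mathcal E_T$, its image vanishes for $w\le T/4\pi$.

To build such measures, fix a real even $k$ whose transform $\int k(v)e^{i\xi v}dv$ is smooth, equals $1$ for $|\xi|\le\frac32$ and vanishes for $|\xi|\ge2$. Put $k_T(v)=Tk(Tv)$ for $T\ge1$. By the Paley–Wiener theorem,
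$$
k_T*f=f\quad(f\in\mathcal E_T),\qquad|k_T(\zeta)|\le CT\,e^{2T|\mathrm{Im}\,\zeta|}(1+|\zeta|)^{-2}.\tag{20}
$$

**Scalar seeds.** The image of $\sqrt y\,e^{\pi r^2y}$ is $\mathcal C_r=\cosh(2\pi rP)\cosh(2\pi r\bar P)$. The second form of (17) shows that the image of $F_\psi$ is
$$K_\psi=\tfrac12\big[\mu(P+\bar P)+\mu(P-\bar P)\big],\qquad|K_\psi|\le H\,\mathcal C_b .$$

**Multiplication by $q$.** This multiplies $\varphi(-1/\tau)$ by $e^{-2\pi i/\tau}$. On images it acts by an operator $U$, which convolves $K/P$ in the variable $t=P^2\ge0$ with
$$\delta(t)+\sum_{n\ge1}\frac{(-4\pi^2)^nt^{n-1}}{n!\,(n-1)!}.$$
So $U$ preserves vanishing on $w<W$, and it maps $\cosh(2\pi rP)$ to $\cosh(2\pi\sqrt{r^2-4}\,P)$. Dropping the signs in the kernel gives the operator for $e^{+2\pi i/\tau}$. Hence $U$ turns a bound $\cosh(2\pi bP)$ into the bound $\cosh(2\pi b'P)$, where $b'=\sqrt{b^2+4}$. Multiplication by $\bar q$ acts in the same way on $\bar P$.

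### 5.4 Opening the gap

Put $H=e^{2\pi(r-b)W}$ and
$$
\psi_1=-\cosh(2\pi ru)\,\mathbf 1_{|u|<W},\qquad\psi_2=rH\cosh(2\pi bu)\,\mathbf 1_{W\le|u|\le W'} .
$$
Note that $|\psi_1|\le H\cosh(2\pi bu)$. Take the Poincaré series of
$$
|1-q|^2\big(\sqrt y\,e^{\pi r^2y}+F_{\psi_1}\big)+F_{\psi_2}.
$$
Both $\mathcal C_r+K_{\psi_1}$ and $K_{\psi_2}$ vanish for $w<W$, so (18) applies to each spin component. The result is the vacuum plus a real density $D$ supported on $w\ge W$. Its main term is
$$
D_0=d_0(P)\,d_0(\bar P),\qquad d_0(P)=\cosh(2\pi rP)-\cosh\big(2\pi\sqrt{r^2-4}\,P\big)\ge0 .
$$
On $w\ge W$ the remaining terms are the following.

- The $s=1$ term from $\psi_1$ is $O(He^{2\pi b'w})$.
- The $s=1$ term from $\psi_2$ is $O(rHe^{2\pi bw})$. It is at least $\frac14rHe^{2\pi bw}$ for $w\le W'$.
- The terms with $s\ge2$ sum to $O(rwHe^{\pi(r+1)w})$. This is $O(He^{2\pi bw})$ because $\theta>\frac12$.
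- The functions $\nu$ in the seeds contribute $O(rwHe^{2\pi bw})$, and nothing for $w\le W'$.

We have $(b'-b)W'\le2$. For $w>W'$ we also have $He^{2\pi bw}\le e^{2\pi rw[1-(1-\theta)(1-W/W')]}$. So there is a fixed $\alpha\in(0,\frac16)$ such that, with $N(w)=e^{2\pi(1-3\alpha)rw}$,
$$
D\ge D_0+He^{2\pi bw}\quad(W\le w\le W'),\qquad|D-D_0|\le N(w)\quad(w>W').\tag{21}
$$

Writing $d_0$ as a product of two hyperbolic sines gives $d_0(P)\ge\frac18e^{2\pi rP}\min(1,P/r)^2$. Hence, on $w\ge W$,
$$
D_0\ge3N(w)\qquad\text{whenever }p\ge e^{-2\pi\alpha rw}.\tag{22}
$$

### 5.5 Positivity near extremality

By (21) and (22), positivity can fail only where $w>W'$ and $p<e^{-2\pi\alpha rw}$. This is the kind of region in which [14] found negative densities. There $|j|=w(w-2p)\ge W^2$.

For each integer $J\ge W^2$, let $\epsilon_J=e^{-2\pi\alpha r\sqrt J}$ and let $\chi_J$ be the indicator function of $[-\epsilon_J,\epsilon_J]$. At spins $\pm J$, add the Poincaré series of the measure
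$$
N(\sqrt J)\,\big(\chi_J-k_{4\pi J}*\chi_J\big)(p)\,dp,\qquad p\ge0 .
$$

The convolution is $O(J\epsilon_J)$. For $p\le\epsilon_J$ the density of this measure is therefore at least $\frac18\sqrt J\,N(\sqrt J)\ge3N(w)$. For $p>\epsilon_J$ its modulus is at most $CJ\epsilon_J\,w\,N(\sqrt J)\le\frac12N(w)$, because $N(w)/w$ is increasing.

By (20) the measure annihilates $\mathcal E_{4\pi J}$, and its total variation is at most $N(\sqrt J)$. So only pairs with $sJ\le w$ contribute to (18). All these terms together vanish for $w<W^2$, and in particular for $w\le W'$. Elsewhere they are bounded by $2w^2N(\sqrt w)\le\frac12N(w)$.

Combining these estimates with (21) and (22), the new density vanishes for $w<W$ and satisfies
$$
e^{\pi rw}\le D\le e^{3\pi rw}\qquad(w\ge W).\tag{23}
$$
The Boltzmann factor is at most $e^{-\pi yw^2}$. The sum over $J$ thus converges absolutely and is modular invariant.

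Appendix B replaces a density obeying (23) by a discrete spectrum with positive integer degeneracies, keeping modular invariance and the support $w\ge W$. Every non-vacuum primary then has
$$
\Delta=\frac{c-1}{12}+P^2+\bar P^2\ \ge\ \frac{c-1}{12}+\frac{W^2}2=(1+R'^2)\frac{c-1}{12}.
$$
This proves (III).

## 6 Conclusions

At large central charge, the best gap bound that follows from the torus partition function is $c/9.1266\ldots$. Rectangular tori already give it. Spin quantization, $T$ invariance and integrality do not change the leading term. Any smaller slope requires further input, and the positivity assumption of [1] is enough to reach $c/12$.

Three limitations remain. The spectra of §5 are partition functions, and we do not claim that they belong to full conformal field theories. We have not computed the constants in (II), nor shown that $c^{1/3}$ is the true order of the correction. Finally, (I) assumes positivity in the expansion (7), as in [1]. Extending it to the coefficients of exact Virasoro blocks would require control of the sign of those blocks.

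## A Poincaré series of seeds with a gap

For real $j$ put
$$\mathcal L_jK(y)=\int K\,e^{-2\pi y(P^2+\bar P^2)}\,d\omega_j .$$
Since $8\,dP\,d\bar P=dj\,d\omega_j$, we have $\varphi(-1/\tau)=\sqrt y\int e^{2\pi ijx}\mathcal L_jK\,dj$.

All our images are $O(e^{Cw})$ at fixed $c$ and vanish for $w<W$. For all of them $\mathcal L_jK$ is continuous in $j$:

- For (19), $K$ itself is continuous.
- For $K=\frac12[\mu(P+\bar P)+\mu(P-\bar P)]$ with $\mu=0$ near the origin, $\mathcal L_jK=2\int_0^\infty\mu(w)e^{-\pi y(w^2+j^2/w^2)}dw/w$.
- The operator $U$ adds to $\mathcal L_jK$ its convolution in $j$ with an integrable function.

The gap in $K$ makes $F(y)$ vanish faster than any power as $y\to0$. So the Poincaré series converges absolutely and locally uniformly.

Consider a modular matrix with lower row $(s,d)$, $s\ge1$, and upper left entry $\bar d$. It sends $\tau$ to $\bar d/s-1/(s^2(\tau+d/s))$. With $K_s=K(P/s,\bar P/s)$, its term in the series is
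$$
\frac{e^{2\pi iJ\bar d/s}}s\sqrt y\int e^{2\pi ij(x+d/s)}\,\mathcal L_jK_s(y)\,dj .
$$
Summing over $d$ in a residue class modulo $s$ periodizes this function in $x$. By Fourier inversion and the continuity just shown, the integral over $j$ becomes a sum over integers. The sum over residue classes gives $\mathrm{Kl}(j,J;s)=\sum_{d\in(\mathbb Z/s)^\times}e^{2\pi i(jd+J\bar d)/s}$, and hence (18).

## B Integer degeneracies

### B.1 Quadrature with unit weights

Let a measure $\mathfrak m$ on an interval of length between $1$ and $2$ have integer mass and Lebesgue density at least $\Lambda$. If $\Lambda\ge Cn^4$, a sum of unit atoms in the interval has the same moments up to degree $n$. The proof adapts the argument of [15].

Split the interval into pieces of unit mass and pick a point $x_i$ in each. Let $f$ be a real polynomial of degree at most $n$ with $\sup|f'|\le1$. Then $|\sum f(x_i)-\int f\,d\mathfrak m|\le2$, and Markov's inequality gives $|f''|\le2n^2$. Define $x_i(f)$ by moving $x_i$ through $f'(x_i)/4n^2$, stopping at the ends of the interval. No move decreases $f$.

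If $\sup|f'|=1$, then $|f'|\ge\frac12$ on a subinterval of length $1/4n^2$. Its middle half contains at least $\Lambda/8n^2-2$ of the points, and each of them gains at least $1/64n^2$. So $\sum f(x_i(f))>\int f\,d\mathfrak m$.

Now send $f$ to the functional $g\mapsto\sum g(x_i(f))-\int g\,d\mathfrak m$. This is a continuous map from the unit ball of polynomials modulo constants to the dual space. On the unit sphere it pairs positively with $f$. By Brouwer's theorem it has a zero, which gives the atoms.

### B.2 The recursion

Each spin carries a frontier in $w$, initially at $\max(W,\sqrt{|j|})$. We maintain two properties. Up to its frontier, the spectrum at each spin is a finite sum of unit atoms. Beyond it, the density differs from the original $D$ by at most $\frac12e^{\pi rw}$.

Choose a spin whose frontier $w_I$ is lowest. Take a cell $I=[p_0,p_1]$ that starts at the frontier, has length between $1$ and $2$, and has integer mass. Set $n=\lceil w_I^4\rceil$ and $T=4\pi w_I^2$. By (23), §B.1 applies. Let $\delta$ be the atoms minus the measure on $I$. It annihilates polynomials of degree at most $n$, and $\|\delta\|\le e^{4\pi rw_I}$.

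If $f\in\mathcal E_T$, then $v\mapsto f(\sqrt{p_1^2+v^2})$ also lies in $\mathcal E_T$. With $\zeta=\sqrt{p^2-p_1^2}$, equation (20) gives
$$
f(p)=\int_0^\infty f\Big(\sqrt{p_1^2+v^2}\Big)\kappa(p,v)\,dv,\qquad
\kappa=(1-\cos4Tv)\big[k_T(v-\zeta)+k_T(v+\zeta)\big].
$$
The cosine does not affect the integral, because the product of the other factors has Fourier support in $[-3T,3T]$.

The kernel $\kappa$ is entire in $p$ and real for real $p$. On the disc of radius $2$ about the centre of $I$ it is bounded by $e^{Cw_I^3}\min(v^2,v^{-2})$. We subtract its Taylor polynomial of degree $n$ and use $r\le w_I/R'$. This shows that $g(v)=\int\kappa\,d\delta$ obeys
$$
|g(v)|\le2^{-n}\,\|\delta\|\,e^{Cw_I^3}\min(v^2,v^{-2})\le e^{-2w_I}\min(v^2,v^{-2}).
$$

Place the measure $g(v)\,dv$ at $p=\sqrt{p_1^2+v^2}$. Then $\delta-g\,dv$ annihilates $\mathcal E_T$. Add its Poincaré series and advance the frontier to $p_1$. This has three effects.

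1. The continuum in $I$ is replaced by the atoms.
2. The density at the same spin changes beyond $I$ by at most $e^{-w_I}$.
3. The terms (18) appear. They vanish for $w\le w_I^2$, and each is bounded by $2e^{4\pi rw_I}$. Every frontier moved so far is at most $w_I+4$, so no finished cell is disturbed.

There are $O(X^3)$ cells with $w_I\le X$. The accumulated change of the density at $w$ is therefore at most
$$
C+Cw^{5/2}e^{4\pi r\sqrt w}\le\tfrac12e^{\pi rw}.
$$
So both properties persist and the recursion never stops.

Each bounded range of $w$ is completed after finitely many steps. The total variation of all corrections below $w=X$ is at most $e^{CrX}$, so their sum converges absolutely for every $\tau$. The limit is modular invariant, and its spectrum is a locally finite sum of unit atoms with $w\ge W$.
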